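# Hitting topological minors in time $2^{O(k\log k)}\cdot n^{O(1)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal F$ be a finite collection of graphs. We give a deterministic algorithm that receives a vertex-weighted $n$-vertex graph and an integer $k$, and finds in time $2^{O(k\log k)}\cdot n^{O(1)}$ a lightest set of at most $k$ vertices meeting every subdivision of a graph in $\mathcal F$. The degree of the polynomial is independent of $\mathcal F$. The published algorithm for the unweighted problem, due to Fomin, Lokshtanov, Panolan, Saurabh, and Zehavi, has no explicit bound on its dependence on $k$, and Sau, Stamoulis, and Thilikos asked for an improvement. The same running time follows for vertex or edge deletion to every minor-closed class, and for edge deletion to every immersion-closed class. The main new tool is a weighted version of the Unique Linkage Theorem.

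## 1 Introduction

Many graph modification problems ask for a few vertices whose removal destroys all occurrences of some forbidden patterns. In this paper the patterns are subdivisions. Given a finite collection $\mathcal F$ of graphs, a *model* in a graph $G$ is a subgraph that is a subdivision of a member of $\mathcal F$. We call $G$ *free* if it contains no model.

> **Weighted $\mathcal F$-TM-Deletion**
>
> **Input:** A graph $G$, weights $w:V(G)\to\mathbb N$, and an integer $k$.
>
> **Objective:** Find a set $S\subseteq V(G)$ of minimum weight such that $|S|\le k$ and $G\setminus S$ is free, or report that there is none.

Every minor-closed class is characterized by finitely many excluded minors [RS20], hence by finitely many excluded topological minors. The problem therefore includes the recognition of the $k$-apices of any minor-closed class $\mathcal G$.

The parametric dependence of this special case has been studied extensively. It is $2^{O(k)}$ when $\mathcal G$ has bounded treewidth [FLMS, KLP+], $2^{O(k\log k)}$ for planar graphs [JLS], and $2^{O(k^2\log k)}$ for graphs of bounded genus [KP]. For arbitrary $\mathcal G$, Sau, Stamoulis, and Thilikos [SST] obtained time $2^{\mathsf{poly}(k)}\cdot n^3$, where the degree of $\mathsf{poly}$ depends on $\mathcal G$. Morelle et al. [MSST] made the algorithm quadratic, and Gorsky, Seweryn, and Wiederrecht [GSW] recently reached $2^{O(k^{16})}\cdot n^2$.

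Topological minors are harder to handle. A free graph may contain arbitrarily large clique minors, and the branch vertices of a model cannot be moved at will inside a flat wall. Even the case $k=0$ is a theorem of Grohe et al. [GKMW]. Fixed-parameter tractability was proved by Golovach et al. [GST] for planar inputs and by Fomin et al. [FLP+] in general. The latter algorithm runs in time $f(k)\cdot n^4$ for a computable function $f$, and its explicit version for inputs of bounded genus is doubly exponential in $k$. Improving this dependence is the first question raised in the concluding section of [SST].

**Our results.** We show that the general problem admits the parametric dependence achieved in [JLS] for Vertex Planarization.

**Theorem 1.** *For every finite collection $\mathcal F$, Weighted $\mathcal F$-TM-Deletion admits a deterministic algorithm running in time $2^{O(k\log k)}\cdot n^{O(1)}$, where the degree of the polynomial does not depend on $\mathcal F$.*

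Under the Exponential Time Hypothesis, the exponent cannot be lowered to $o(k)$, already for Vertex Cover.

**Theorem 2.** *For a fixed class $\mathcal G$, one can find in time $2^{O(k\log k)}\cdot n^{O(1)}$ a lightest set, if one exists,*

1. *of at most $k$ vertices whose deletion yields a graph in $\mathcal G$, if $\mathcal G$ is minor-closed;*
2. *of at most $k$ edges whose deletion yields a graph in $\mathcal G$, if $\mathcal G$ is minor-closed, is defined by finitely many excluded topological minors, or is closed under weak immersions.*

For immersions, Giannopoulou et al. [GPR+] gave a single-exponential algorithm when all obstructions are connected and one of them is planar and subcubic.

Both theorems rest on the following statement about linkages, which are defined in Section 2.

**Theorem 3.** *For every $\ell$ there exist $s\in\mathbb N$, $\gamma>0$, and a polynomial-time algorithm that receives a graph $G$ with non-negative vertex weights of total $1$ and an $\ell$-linkage $L$ of $G$, and outputs one of the following:*

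- *a linkage equivalent to $L$ of weight at most $1-\gamma$, or*
- *a set $Z$ of at most $s$ vertices such that every component of $G\setminus Z$ has weight at most $1/2$.*

The Unique Linkage Theorem provides small separators when every equivalent linkage uses all the vertices. Theorem 3 needs only that every equivalent linkage uses almost all the weight.

**Our techniques.** The algorithms of [SST] and [FLP+] remove irrelevant vertices until the treewidth is small. Ours does not reduce the treewidth. Flat walls appear only in its analysis, where irrelevant vertices are found in walls of constant size.

We first combine Theorem 3 with iterative reweighting, in the style of Brönnimann and Goodrich [BG]. This yields $O(k\log n)$ separations of order $O(k)$ such that every solution meets the small side of one of them.

We then count the ways in which a solution can act behind a boundary of size $t$. Baste et al. [BST] proved that, for minors, boundaried graphs have representatives of linear size. We need a version for topological minors that also tolerates deletions on the boundary. Applying it to many partial solutions at once shows that deleting $j\le t$ vertices from a given graph produces only $t^{O(j)}$ different behaviors.

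Finally, we process the unbreakable tree decomposition of Cygan et al. [CKL+] from the leaves up. At each bag, the first result tells us where to branch, and the second bounds the cost by a factor of $k^{O(1)}\log n$ per deleted vertex.

**Organization of the paper.** Section 2 collects definitions and known results. Section 3 proves Theorem 3 and derives the branching lemma. Section 4 counts partial solutions. Sections 5 and 6 prove Theorems 1 and 2, and Section 7 discusses what remains open.

## 2 Definitions and preliminary results

### 2.1 Basic concepts

**Some conventions.** We fix a non-empty finite collection $\mathcal F$ of non-empty graphs, each on at most $h$ vertices, where $h\ge3$. Constants and the $O$-notation may depend on $\mathcal F$, but the degrees of polynomial running times do not. A *solution* of $G$ is a set $S$ such that $G\setminus S$ is free.

A free graph has no subdivision of $K_h$, so it has bounded degeneracy [Mad]. We also use Menger's theorem, the grid theorem, and the standard relations between treewidth, brambles, and balanced separators.

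A vertex set is *connected* if it induces a connected graph. The *order* of a separation $(A,B)$ is $|A\cap B|$. A set $\Lambda\subseteq V(G)$ is *$(q,z)$-unbreakable* in $G$ if every separation $(A,B)$ of order at most $z$ satisfies $|A\cap\Lambda|\le q$ or $|B\cap\Lambda|\le q$.

**Linkages.** An *$\ell$-linkage* is a union of at most $\ell$ disjoint paths, where one-vertex paths are allowed. Two linkages are *equivalent* if their paths have the same pairs of ends.

The *branch vertices* of a model $M$ are the images of all the vertices of the corresponding member of $\mathcal F$. Let $L(M)$ be obtained from $M$ by deleting the edges incident with branch vertices. It is an $h^2$-linkage on $V(M)$, and replacing it by any equivalent linkage gives a model again. Likewise, for any vertex set $D$, we may replace the $(h^2+|D|)$-linkage $L(M)\setminus D$ by any equivalent linkage of $G\setminus D$.

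### 2.2 Known results

**Proposition 4** ([GKMW, RS13]). *One can find a model, if one exists, in polynomial time. For fixed $\ell$, the same holds for an $\ell$-linkage with prescribed pairs of ends.*

**Proposition 5** (Unique Linkage Theorem [RS21, KW]). *For every $\ell$ there is an integer $\omega$ with the following property. If $L$ is an $\ell$-linkage of $G$ and every linkage equivalent to $L$ contains all vertices of $G$, then $\mathsf{tw}(G)\le\omega$.*

**Proposition 6** ([RS13]). *Let $Z\subseteq V(G)$ and consider a clique minor of $G$ with at least $3|Z|/2$ branch sets. Suppose that no separation $(A,B)$ of order less than $|Z|$ has $Z\subseteq A$ and $A$ disjoint from some branch set. Then, for every partition of $Z$ into non-empty sets $Z_i$, there are disjoint connected sets $T_i$ with $T_i\cap Z=Z_i$.*

The next statement is the confluent flow theorem, specialized to undirected graphs.

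**Proposition 7** ([CKLR+]). *Consider a graph with $p$ sinks and non-negative demands on its vertices. Suppose that all demands can be routed to the sinks so that each vertex carries at most $\theta$ units, including its own demand. Then one can find in polynomial time $p$ disjoint connected sets that cover all the demand, each containing one sink and having demand at most $\theta(1+\ln p)$.*

**Proposition 8** ([Win]). *Let $G$ be connected and $\Delta\ge3$. If $G\setminus Z$ has at most $(\Delta-2)|Z|+2$ components for every $Z\subseteq V(G)$, then $G$ has a spanning tree of maximum degree at most $\Delta$.*

Let $(T,\chi)$ be a rooted tree decomposition. The *adhesion* $\mathsf{adh}(x)$ of a node $x$ is the intersection of $\chi(x)$ with the bag of its parent, and is empty at the root. Let $\mathsf{cone}(x)$ be the union of the bags in the subtree of $x$, and let $\mathsf{int}(x)=\mathsf{cone}(x)\setminus\mathsf{adh}(x)$.

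**Proposition 9** ([CKL+]). *Given $G$ and $K$, one can compute in time $2^{O(K\log K)}\cdot n^{O(1)}$ a rooted tree decomposition whose adhesions have size at most $K$ and whose bags are $(K,K)$-unbreakable in $G$. Moreover, for every non-root node $x$, the set $\mathsf{int}(x)$ is connected and has neighborhood $\mathsf{adh}(x)$.*

### 2.3 Flat walls

We use flat walls as defined in [SST, Section 3]. A flat wall $W$ comes with a connected subgraph $\Gamma\supseteq W$, its *compass*, which is attached to the rest of the graph only along the perimeter of $W$. The compass has a *rendition*: it is divided into edge-disjoint *flaps*, drawn in disjoint cells of a disk, and each flap meets the others in at most three *nodes*.

**Proposition 10** ([KTW]; in this form [SST, Section 3.3]). *For every $p$ there is an $f$ such that, for every odd $r\ge3$, every $K_p$-minor-free graph of treewidth greater than $fr$ has a flat $r$-wall after the removal of at most $f$ vertices.*

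We measure distances in $W$ in bricks. A *bridge* is a $W$-bridge of $\Gamma$. The *territory* $V_C$ of a cycle $C$ of $W$ consists of the vertices of $W$ on or inside $C$, together with the internal vertices of all bridges attached to at least one of them. Territories are connected.

**Proposition 11.** *There is an absolute constant $g_0$ such that the following hold, where* deep *means at distance more than $g_0$ from the perimeter.*

1. *If a bridge has a deep attachment $v$, then all its attachments are within distance $g_0$ of $v$.*
2. *For every $\ell$ there is a $g$ with the following property. Let $C_1,\dots,C_g$ be disjoint nested deep cycles of $W$, with $C_1$ innermost. Let $G$ be any graph that contains these cycles and in which every edge incident with $V_{C_g}$ belongs to $\Gamma$. Then every $\ell$-linkage of $G$ with no end in $V_{C_g}$ is equivalent to one that avoids $V_{C_1}$.*

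These are standard facts, and we recall their derivation. A path traversing a flap uses two of its at most three nodes, so two disjoint paths cannot traverse the same flap. Hence a path cannot cross the curve traced by a cycle of $W$ without meeting that cycle. This gives the first item.

For the second item, consider the flaps drawn inside $C_{g-g_0}$, restricted to $G$. Replace each of them by the edges $uv$ such that it contains a path between the nodes $u$ and $v$ avoiding the third node. Linkages translate in both directions, and the cycles further inside become disjoint nested cycles of a plane graph. By [RS22, (3.1)], a vertex of a plane part that is insulated from the ends and from the rest of the graph by sufficiently many nested cycles can be deleted while keeping an equivalent linkage. Apply this in turn to every node of a flap meeting $V_{C_1}$.

## 3 Combinatorial results for branching

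### 3.1 A weighted unique linkage theorem

Fix $\ell$, and let $\omega$ be given by Proposition 5. A linkage *avoids weight $\theta$* if the vertices outside it have total weight at least $\theta$. We first show that an unused connected set can be exchanged for a heavy part of the linkage.

**Lemma 12.** *There is an $m$, depending only on $\ell$, with the following property. Let $L$ be an $\ell$-linkage of a vertex-weighted graph $G$, and let $C,T_1,\dots,T_m$ be disjoint connected sets. Suppose that $L$ avoids $C$, and that each $T_i$ has a neighbor in $C$ and weight at least $\theta$. Then one can find in polynomial time an equivalent linkage that avoids weight $\theta/(\omega+1)$.*

*Proof.* Suppose that some equivalent linkage of $G\setminus C$ avoids a vertex $v\notin C$. If $v$ lies in no $T_i$, delete it. If $T_i=\{v\}$, we are done. Otherwise, contract $v$ into a neighbor in the same $T_i$ and add up their weights. The hypotheses are preserved, and an answer for the smaller graph lifts to $G$. We may thus assume that every equivalent linkage of $G\setminus C$ is spanning, so $\mathsf{tw}(G\setminus C)\le\omega$.

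Set $R_0=C$, $L_0=L$, and $I_0=[m]$. We construct disjoint subpaths $R_1,R_2,\dots$ of $L$, linkages $L_1,L_2,\dots$ equivalent to $L$, and sets $I_0\supseteq I_1\supseteq\cdots$ such that:

- $L_j$ avoids $R_j$ and contains $L\setminus(R_1\cup\dots\cup R_j)$;
- for $i\in I_j$, the set $T_i$ meets each of $R_1,\dots,R_j$.

Assume that stage $j$ is complete. If $T_i\subseteq R_1\cup\dots\cup R_j$ for some $i\in I_j$, we stop. Otherwise, each such $T_i$ has a vertex $x_i\notin R_1\cup\dots\cup R_j$ with a neighbor in one of $R_0,\dots,R_j$.

The graph $L\setminus(R_1\cup\dots\cup R_j)$ consists of at most $\ell+j$ paths. Hence at least $|I_j|/((j+1)(\ell+j))$ of the vertices $x_i$ lie on the same such path $P$ and have a neighbor in the same $R_p$. Let $x_a$ and $x_b$ be the first and last of them on $P$, and let $I_{j+1}$ index the others. Let $R_{j+1}$ be the interior of the subpath of $P$ between $x_a$ and $x_b$.

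The linkage $L_p$ contains $P$ and avoids the connected set $R_p$. We obtain $L_{j+1}$ from $L_p$ by replacing $R_{j+1}$ with a path through $R_p$. Both conditions are maintained.

Choose $m$ so large that $|I_j|\ge\omega+2$ for all $j\le\omega+2$. If stage $\omega+2$ were completed, the sets $R_p\cup T_i$ with $p\in[\omega+2]$ and $i\in I_{\omega+2}$ would form a bramble of order at least $\omega+2$ in $G\setminus C$. This contradicts the treewidth bound. So we stop at some $j\le\omega+1$. Then some $R_p$ has weight at least $\theta/(\omega+1)$, and we output $L_p$. ∎

*Proof of Theorem 3.* Choose $p\ge2$ with $p\ge8m(1+\ln p)$, and set
$$\eta=\frac1{2(2p+\ell+1)},\qquad \gamma=\frac{\eta}{2(\omega+1)}.$$
Let $Z_0$ be the set of vertices of weight greater than $\eta$, so $|Z_0|\le1/\eta$. We reset their weights to zero and will include $Z_0$ in $Z$. As soon as we find an equivalent linkage avoiding weight $\gamma$, we output it.

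A *certificate* for a set $C$ is a set $Z_C$ of fewer than $p$ vertices such that every component of $G\setminus Z_C$ meeting $C$ has weight at most $1/2$. A single vertex is its own certificate.

*Claim.* Given a connected set $C$ and an equivalent linkage $L'$ avoiding it, we can either finish or find a certificate for $C$.

We may assume that the weight outside $L'$ is less than $\eta$. Cut $L'$ greedily into disjoint subpaths, called *segments*, with weights in $[\eta,2\eta]$, leaving over weight at most $\ell\eta$. Pick one vertex in each segment and apply Menger's theorem to the picked vertices and $C$.

Suppose that a set of fewer than $p$ vertices separates them. A segment avoiding this set cannot reach $C$ after its removal. The weight that can reach $C$ is therefore at most $(2p+\ell+1)\eta=1/2$, and we have a certificate.

Otherwise there are $p$ disjoint paths from picked vertices to $C$. Stop each of them just before $C$ and declare its last vertex a sink. Route the weight of each of the corresponding $p$ segments along the segment and then along its path. This flow lies in $G\setminus C$, has value at least $p\eta$, and puts at most $4\eta$ units on each vertex.

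Proposition 7 gives $p$ disjoint connected sets adjacent to $C$, each of demand at most $4\eta(1+\ln p)$. Those of demand less than $\eta/2$ account for at most $p\eta/2$. Thus at least $p/(8(1+\ln p))\ge m$ of them have weight at least $\eta/2$, and we finish by Lemma 12. This proves the claim.

We now maintain a partition of $V(G)$ into connected parts, starting from singletons. Let $Q$ be obtained by contracting the parts. The ends of $L$ will remain singletons, and $Q$ will always have a linkage with the same pairs of ends as $L$. Call a part *avoidable* if some such linkage of $Q$ avoids it.

While two avoidable parts are adjacent, compute certificates for both using the claim, and merge them. A linkage avoiding one of the two survives the merge. When the process ends, the avoidable parts form an independent set of $Q$, and every part is a union of at most two sets that have certificates.

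We claim that $\mathsf{tw}(Q)$ is bounded. Fix a linkage $L^*$ of $Q$ with the required ends, and let $W$ be any wall in $Q$. Contract each avoidable vertex of $L^*$ into a neighbor on $L^*$. Contract each other avoidable vertex of $W$ into a neighbor in $W$, and delete the remaining avoidable vertices.

The resulting graph still has the required linkage. Each of its vertices comprises at most six vertices of $Q$, exactly one of which is not avoidable. Hence all equivalent linkages are spanning, and its treewidth is at most $\omega$. It follows that $\mathsf{tw}(W)<6(\omega+1)$. By the grid theorem, $\mathsf{tw}(Q)\le\omega'$ for some $\omega'$ depending only on $\ell$.

Compute at most $\omega'+1$ parts whose removal from $Q$ leaves components of weight at most $1/2$. Let $Z$ consist of $Z_0$ and the at most $2(\omega'+1)$ certificates belonging to these parts. A component of $G\setminus Z$ that meets one of these parts has weight at most $1/2$ by its certificates. Every other component has weight at most $1/2$ by the choice of the parts. ∎

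### 3.2 Finding the bottlenecks

**Lemma 13.** *There are constants $c\in\mathbb N$ and $\varepsilon\in(0,1)$ and a polynomial-time algorithm with the following specifications.*

**Input:** *A non-free graph $G$, an integer $k\ge1$, and non-negative vertex weights $y$ of total $4k$.*

**Output:** *Either a model of weight at most $1$, or a separation $(A,B)$ of order at most $ck$ with $y(A),y(B)\ge\varepsilon$.*

*Proof.* Take $s$ and $\gamma$ from Theorem 3 for $\ell=h^2$. Set $\varepsilon=1/(4s+2\ell+1)$ and $c=\lceil8(s+1)/(\gamma\varepsilon^2)\rceil$. If some vertex $v$ has weight at least $\varepsilon$, output $(\{v\},V(G))$. Otherwise find a model $M$, and suppose that its weight $\mu$ exceeds $1$.

Cut $L(M)$ into at most $1/\varepsilon$ segments with weights in $[\varepsilon\mu,2\varepsilon\mu]$, leaving over weight at most $\ell\varepsilon\mu$. If two segments can be separated by at most $ck$ vertices, output the corresponding separation.

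Otherwise every two segments are joined by $ck$ disjoint paths, and the $s+1$ lightest of these have total weight at most $4(s+1)/c$. Let $J$ be the union of $L(M)$ and these light paths, over all pairs of segments. The added weight is at most $\gamma/2$.

After the removal of any $s$ vertices from $J$, all untouched segments lie in one component. Their weight is at least $\mu-(2s+\ell)\varepsilon\mu>\mu/2$. Apply Theorem 3 to $J$, with weights $y/\mu$ on $V(M)$ and zero elsewhere. The second outcome is impossible, so we obtain a model of weight at most
$$(1-\gamma)\mu+\gamma/2\le\mu-\gamma/2.$$
Repeating this step $O(k)$ times completes the algorithm. ∎

**Lemma 14.** *There is a polynomial-time algorithm with the following specifications.*

`Find-Bottlenecks`$(G,k,\Lambda,q)$

**Input:** *A non-free graph $G$ on at most $n$ vertices, where $n\ge2$, an integer $k\ge1$, and a $(q,ck)$-unbreakable set $\Lambda$.*

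**Output:** *A list of $O(k\log n)$ separations $(A,B)$ of order at most $ck$ with $|A\cap\Lambda|\le q$, such that every solution of size at most $k$ meets one of the sets $A$.*

*Proof.* Start with weight $u(v)=1$ on every vertex. In each round, scale $u$ to total $4k$ and apply Lemma 13. If a model is returned, double $u$ on its vertices. If a separation is returned, name its sides so that $|A\cap\Lambda|\le q$, add it to the list, and set $u$ to zero on $A$. Stop when $u$ vanishes or the number of rounds exceeds $4k\ln n/\varepsilon$.

Suppose that a solution $S$ of size at most $k$ avoids all listed sets $A$. Then $u$ never vanishes on $S$. Let $i$ and $j$ be the numbers of rounds of the two kinds. Since $S$ meets every model, some vertex of $S$ is doubled at least $i/k$ times. Therefore
$$2^{i/k}\le u(V(G))\le n\Big(1+\frac1{4k}\Big)^i\Big(1-\frac{\varepsilon}{4k}\Big)^j.$$
This gives $(\ln2-\frac14)i+\frac\varepsilon4j\le k\ln n$, so $i+j\le4k\ln n/\varepsilon$, a contradiction. ∎

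## 4 Counting partial solutions

### 4.1 Boundaried graphs

A *$t$-boundaried graph* $\mathbf G=(G,X)$ is a graph with a set $X$ of $t$ vertices labeled bijectively by $[t]$. The graph $\mathbf G\oplus\mathbf O$ is obtained from the disjoint union by identifying equally labeled vertices and merging parallel edges.

A *test* is a pair $(\mathbf O,Z)$, where $\mathbf O$ is $t$-boundaried and $Z$ is a set of boundary vertices, specified by their labels. We write $\mathbf G\equiv\mathbf G'$ if, for every test, $(\mathbf G\oplus\mathbf O)\setminus Z$ is free exactly when $(\mathbf G'\oplus\mathbf O)\setminus Z$ is free. If this holds for all tests with $Z=\emptyset$, the two graphs have the same *type*. Freeness is definable in monadic second-order logic, so $\equiv$ has finitely many classes for each $t$ [Cou].

We call $(G,X)$ *tame* if $X$ has $2h$ pairwise disjoint, possibly empty, subsets $Z_i$ such that each $G\setminus Z_i$ is free. Free graphs are tame, and $\equiv$ preserves tameness.

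**Lemma 15.** *Every tame $t$-boundaried graph is $\equiv$-equivalent to one with $O(t+1)$ vertices and edges.*

The proof occupies Sections 4.2–4.4. We start with a variant of a known sparsity argument; see [KLP+].

**Lemma 16.** *Let $(G,X)$ be tame, let $Y\subseteq V(G)$, and let $\mathcal C$ be a family of disjoint connected subsets of $V(G)\setminus(X\cup Y)$. Then:*

1. *$G[Y]$ has $O(|Y|)$ edges;*
2. *only $O(|Y|)$ members of $\mathcal C$ have at least $2h$ neighbors in $Y$;*
3. *the members of $\mathcal C$ have $O(|Y|+1)$ distinct neighborhoods in $Y$.*

*Proof.* Every edge survives in some $G\setminus Z_i$, which gives the first item.

For each $i$, start with the edgeless graph on $Y\setminus Z_i$ and go through $\mathcal C$. Whenever a member has two neighbors in $Y\setminus Z_i$ that are not yet adjacent, use it to add that one edge. The resulting graph $G_i$ is a topological minor of $G\setminus Z_i$. It thus has bounded degeneracy, $O(|Y|)$ edges, and $O(|Y|+1)$ cliques, all of size less than $h$.

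Only $O(|Y|)$ members are used in the $2h$ runs. For any other member $C$, the set $(N(C)\cap Y)\setminus Z_i$ is a clique of $G_i$ for every $i$. Taking $i=1,2$ gives $|N(C)\cap Y|<2h$. Hence $N(C)\cap Y$ avoids some $Z_i$ and is itself a clique of $G_i$. ∎

### 4.2 Minimal representatives

Let $\mathbf R=(R,X)$ be a tame graph with the fewest vertices in its class. We may assume that $t\ge1$. Minimality has two consequences.

- **(M1)** Every $v\notin X$ is *essential*: for some test, $(\mathbf R\oplus\mathbf O)\setminus Z$ has a model and all its models contain $v$.
- **(M2)** There is a non-decreasing function $\psi$, depending only on $\mathcal F$, such that $|U|\le\psi(|N(U)|)$ for every $U\subseteq V(R)\setminus X$.

For (M2), note that $(R[U\cup N(U)],N(U))$ can be replaced by a smallest graph of its own class without changing the class of $\mathbf R$.

For $Y\supseteq X$, let $\Phi(Y)$ be the number of components of $R\setminus Y$ plus the number of edges of $R[Y]$. By (M2), only boundedly many components share a neighborhood of size less than $2h$. Lemma 16 then gives $\Phi(Y)\le\beta|Y|$ for an integer constant $\beta\ge1$.

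Fix $Y\supseteq X$ maximizing $\Phi(Y)-2\beta|Y|$, and let $H=R\setminus Y$. The graph $H$ is free, and comparing $Y$ with $X$ gives $|Y|\le2t$. Comparing $Y$ with $Y\cup Z$, for a set $Z$ inside a component $H_0$ of $H$, shows that $H_0\setminus Z$ has at most $2\beta|Z|+1$ components. It also shows that every vertex of $H$ has at most $2\beta+1$ neighbors in $Y$.

By Proposition 8, each component of $H$ has a spanning tree of bounded degree. Root these trees and repeatedly cut off a lowest subtree with at least $2h$ neighbors in $Y$. Together with the remainders, this partitions $V(H)$ into connected parts, each with $O(1)$ neighbors in $Y$. There are $O(t)$ parts, by Lemma 16 and the bound on $\Phi$. *Mark* one vertex in each part.

For $A\subseteq V(H)$, let $\partial A$ be the set of vertices of $A$ that are marked or have a neighbor in $H\setminus A$. Every part that meets $A$ meets $\partial A$. Applying also (M2) to $A\setminus\partial A$, we get
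$$|N(A)\cap Y|=O(|\partial A|)\qquad\text{and}\qquad|A|\le\psi'(|\partial A|)\tag{1}$$
for a non-decreasing function $\psi'$ depending only on $\mathcal F$. Moreover, every separation $(A_1,A_2)$ of $H[A]$ satisfies
$$\partial A\cap A_i\ \subseteq\ \partial A_i\ \subseteq\ (\partial A\cap A_i)\cup(A_1\cap A_2).\tag{2}$$
Our goal is to prove that $|A|=O(|\partial A|)$ for every $A$.

### 4.3 The flat wall case

The next lemma finds a vertex that is irrelevant for all tests at once. The idea of forcing a model across an annulus at boundedly many prescribed places is the combing technique of [GST]; see also [BST, FLP+]. A *square* subwall is one formed by consecutive horizontal and vertical paths.

**Lemma 17.** *For every $d$ there is an $r_0$ with the following property. Let $D\subseteq V(R)$ have size at most $d$, and let $W$ be a flat wall of a subgraph of $R\setminus D$, with compass $\Gamma$. Let $C$ be the perimeter of a deep square $r_0$-subwall $W_0$. Suppose that $V_C\cap X=\emptyset$ and that every edge of $R\setminus D$ incident with $V_C$ belongs to $\Gamma$. Then some vertex of $W_0$ is not essential.*

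*Proof.* Let $\ell=h^2+d$ and take $g$ from Proposition 11. Let $W'$ be the subwall formed by the first $r_1$ and the last $r_1+1$ horizontal and vertical paths of $W_0$. Here $r_1$ depends only on $\ell$, and $r_0$ will be much larger. The *core* is the square part of $W_0$ strictly between these two groups of paths.

A *ring* is a closed band of bricks of $W'$, of width $2g_0$, surrounding the core. For large $r_1$ there are $2\ell+1$ rings, far from each other, from $C$, and from the core, such that:

- each brick $b$ of a ring is the innermost of $g$ disjoint nested cycles of $W'$, the outermost of which we call $C_b$;
- the sets $N_i=\bigcup\{V_{C_b}: b\text{ is a brick of ring }i\}$ are pairwise disjoint.

The second property uses Proposition 11(1). Let $\mathbf R_i=(R_i,X)$ be obtained from $\mathbf R$ by deleting, for each brick $b$ of ring $i$, all edges of $E(\Gamma)\setminus E(W')$ incident with $V_b$.

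*Every test that has a model with $\mathbf R$ has one with some $\mathbf R_i$.* Let $M$ be a model. The linkage $L(M)\setminus D$ has at most $2\ell$ ends, so some $N_i$ contains none of them. Treat the bricks $b$ of ring $i$ one at a time: reroute the linkage off $V_b$ by Proposition 11(2), and then delete the edges associated with $b$. No edge of $W'$ is ever deleted, so the proposition remains applicable.

*In $R_i$, the core lies behind a bounded boundary.* Let $T$ consist of $D$ and the vertices of degree three of $W'$. Its size does not depend on $r_0$. Let $U_i$ be the vertex set of the component of $R_i\setminus T$ containing the core.

By Proposition 11(1), a path of $R_i\setminus D$ that starts in the core and leaves $V_C$ visits a vertex of $W$ on or inside a brick $b$ of ring $i$. Only edges of $W'$ remain at $V_b$, so this path meets $T$. Hence $U_i\subseteq V_C$, and in particular $U_i\cap X=\emptyset$.

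For every test we can therefore write
$$(\mathbf R_i\oplus\mathbf O)\setminus Z=(\mathbf P_i\oplus\mathbf O')\setminus(Z\cap T),$$
where $\mathbf P_i=(R_i[U_i\cup T],T)$ and $\mathbf O'$ comprises everything outside $U_i$ except $Z\setminus T$. Call two tests *$i$-similar* if they give the same set $Z\cap T$ and $\equiv$-equivalent graphs $\mathbf O'$. The number of similarity classes is bounded independently of $r_0$.

For each $i$ and each class whose tests have a model with $\mathbf R_i$, fix one test and one model $M$. The linkages $L(M)\setminus D$ have boundedly many ends in total. If $r_0$ is large, the core contains $g$ disjoint nested cycles whose outermost territory has none of these ends. Let $v$ be a vertex of the innermost cycle.

By Proposition 11(2), each fixed test has a model with $\mathbf R_i$ that avoids $v$. Gluing $\mathbf P_i\setminus v$ to the equivalent graphs $\mathbf O'$ shows that the same holds for all $i$-similar tests. Thus $v$ is not essential. ∎

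**Lemma 18.** *For every $p$ there is a constant $\lambda_p$ such that $|A|\le\lambda_p|\partial A|$ whenever $H[A]$ is $K_p$-minor-free.*

*Proof.* Let $x=|\partial A|$; we may assume that $x\ge1$. Take $f$ from Proposition 10, and $r_0$ from Lemma 17 for $d=f+2h$.

Suppose that $\mathsf{tw}(H[A])>fr$ for a large odd $r$. After the removal of a set $D_0$ of at most $f$ vertices, $H[A]$ has a flat $r$-wall. This wall has $\Omega(r^2)$ deep square $r_0$-subwalls whose perimeters have disjoint territories. By (1) and Lemma 16, only $O(x)$ of these territories meet $\partial A$ or have at least $2h$ neighbors in $Y$. To any other territory we could apply Lemma 17, with $D$ consisting of $D_0$ and its neighbors in $Y$, contradicting (M1).

Thus $\mathsf{tw}(H[A])=O(\sqrt x)$. So there is a separation $(A_1,A_2)$ of order at most $\kappa\sqrt x$ in which each side contains at least a third of $\partial A$, where $\kappa$ depends only on $p$ and $\mathcal F$. By (2), the numbers $x_i=|\partial A_i|$ satisfy
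$$x/3\le x_i\le 2x/3+2\kappa\sqrt x,\qquad x_1+x_2\le x+2\kappa\sqrt x.$$

Fix a large constant $x_0$. We show by induction that $|A|\le\lambda_p(x-20\kappa\sqrt x)$ for $x\ge x_0$. For $x\le3x_0$ this follows from (1), if $\lambda_p$ is large. For larger $x$ we have $x_0\le x_i<x$. Adding the two bounds completes the induction, because $\sqrt{x_1}+\sqrt{x_2}\ge1.1\sqrt x$. The case $x<x_0$ of the lemma also follows from (1). ∎

### 4.4 The clique minor case

In an unbreakable graph with a large clique minor, routing questions become local. This principle is used in [GKMW] and [SSS+]. Here it lets us move part of a model into an isomorphic neighborhood. We set
$$\ell=h^2+3h,\qquad z=2\ell+h,\qquad q=\psi'(3z),\qquad p=q+3\ell+h+1.$$

**Lemma 19.** *If $A$ is $(q,z)$-unbreakable in $H[A]$ and $H[A]$ has a $K_p$-minor, then $|A|=O(|\partial A|)$.*

*Proof.* Let $D_0$ be the set of vertices of degree greater than $q$ in $H[A]$. We first show that $|D_0|<h$. Otherwise, replace $h$ of its vertices by $h-1$ copies each, every copy keeping the neighbors of the original outside these $h$ vertices. Let $Z$ be the set of copies, and keep $p-h$ untouched branch sets.

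A separation forbidden by Proposition 6 would have some copy, with all its neighbors, on the first side, while its second side would meet every kept branch set. Putting the $h$ original vertices in the separator then contradicts unbreakability. So Proposition 6 applies. Pairing the copies suitably gives a subdivision of $K_h$ in $H$, a contradiction.

Let $J=H[A]\setminus D_0$, and keep $p-h$ branch sets contained in $J$. As $J$ has bounded degree, it contains $\Omega(|V(J)|)$ disjoint balls of radius $3q+1$. By (1) and Lemma 16, only $O(|\partial A|)$ of them meet $\partial A$ or have at least $2h$ neighbors in $Y$, and they have $O(|\partial A|)$ distinct neighborhoods in $Y$.

Suppose that $|A|/|\partial A|$ is large. Then there are $q+2$ disjoint balls that avoid $\partial A$ and have the same neighborhood $Y_0$ in $Y$, with $|Y_0|<2h$. We may choose them pairwise isomorphic, by maps that preserve the center and the adjacency to each vertex of $D=D_0\cup Y_0$. Let $B_0$ be one of them and $v$ its center. We show that $v$ is not essential, contradicting (M1).

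Consider a test $(\mathbf O,Z)$ with a model $M$. Let $G=(\mathbf R\oplus\mathbf O)\setminus(Z\cup D)$ and $L=L(M)\setminus D$. The vertices of our balls have the same neighbors in $G$ as in $J$. Let $E$ be the set of the at most $2\ell$ ends of $L$. Every edge of $M$ outside $L$ has both endpoints in $E\cup D$.

For $P\subseteq V(G)$, let $\mathsf{bd}(P)$ be the set of vertices of $P$ with a neighbor in $G\setminus P$. Call $P$ *small* if $|\mathsf{bd}(P)|\le2\ell$ and $|P\cap V(J)|\le q$.

If $|\mathsf{bd}(P)|\le2\ell$ and $P$ misses a branch set, then $P$ is small. Indeed, after adding $D_0$ to both sides, $P$ induces a separation of $H[A]$ of order at most $z$ whose other side meets every branch set. In particular $E$ is small. Choose a small $P\supseteq E$ with $|\mathsf{bd}(P)|$ minimum.

Let $P_{\rm in}$ be the union of the components of $G[P]$ that contain a vertex within distance $q$ of $v$, and let $P_{\rm out}=P\setminus P_{\rm in}$. Since $P$ is small, $P_{\rm in}$ lies within distance $2q$ of $v$. One of the other $q+1$ balls, say $B_1$, avoids $P$. Let $\varphi:B_0\to B_1$ be the isomorphism, and set
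$$P'=\varphi(P_{\rm in})\cup P_{\rm out}.$$
Let $\pi$ act as $\varphi$ on $P_{\rm in}$ and as the identity on $P_{\rm out}$. It is an isomorphism from $G[P]$ to $G[P']$ that maps $\mathsf{bd}(P)$ onto $\mathsf{bd}(P')$ and preserves adjacency to $D$. Note that $v\notin P'$.

Let $G'$ be obtained from $G$ by deleting $v$ and $P'\setminus\mathsf{bd}(P')$. At least $3\ell$ branch sets avoid $P'\cup\{v\}$. We claim that Proposition 6 applies to them and to $\mathsf{bd}(P')$ in $G'$.

Otherwise, let $(A_1,A_2)$ be a forbidden separation and put $Q=A_1\cup P'\cup\{v\}$. Then $\mathsf{bd}(Q)\subseteq(A_1\cap A_2)\cup\{v\}$, so $Q$ is small. The component of $G[Q]$ containing $v$ lies within distance $q$ of $v$, and thus misses $P'$.

Let $Q_{\rm in}$ and $Q_{\rm out}$ be the unions of the components of $G[Q]$ that meet $\varphi(P_{\rm in})$ and $P_{\rm out}$, respectively. The set $Q_{\rm in}$ and its neighbors lie in $B_1$, so these two unions are disjoint. The set $\varphi^{-1}(Q_{\rm in})\cup Q_{\rm out}$ contains $P$ and has at most $q$ vertices in $J$. Its boundary has size at most
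$$|\mathsf{bd}(Q_{\rm in})|+|\mathsf{bd}(Q_{\rm out})|\le|A_1\cap A_2|<|\mathsf{bd}(P)|.$$
This contradicts the choice of $P$ and proves the claim.

The edges of $L$ that are not in $G[P]$ form disjoint paths with ends in $\mathsf{bd}(P)$. By Proposition 6, the images of their ends under $\pi$ can be joined in the same pairs by disjoint paths of $G'$ that meet $P'$ only at their ends. Combine these paths with the image under $\pi$ of the rest of $M$, keeping $D$ fixed. The result is a model that avoids $v$. ∎

*Proof of Lemma 15.* We show by induction that $|A|\le\lambda(|\partial A|-2z)$ whenever $|\partial A|>2z$, for a suitable constant $\lambda$.

Suppose that $H[A]$ has a separation $(A_1,A_2)$ of order at most $z$ with more than $2z$ vertices of $\partial A$ in each of $A_1\setminus A_2$ and $A_2\setminus A_1$. By (2), we have $2z<|\partial A_i|<|\partial A|$ and $|\partial A_1|+|\partial A_2|\le|\partial A|+2z$. Adding the bounds for $A_1$ and $A_2$ gives the claim.

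Otherwise every separation of order at most $z$ has a side with $|\partial A_i|\le3z$, and hence $|A_i|\le q$ by (1). So $A$ is $(q,z)$-unbreakable in $H[A]$. Lemma 18 or Lemma 19 gives $|A|=O(|\partial A|)$. This suffices because $|\partial A|\le(2z+1)(|\partial A|-2z)$.

Finally, $\partial V(H)$ is the set of the $O(t)$ marked vertices. Using (1) if it has size at most $2z$, we conclude that $R$ has $O(t)$ vertices. By Lemma 16, it has $O(t)$ edges. ∎

### 4.5 Few deletions produce few types

By Lemma 15, there is a constant $b\ge1$ such that, for $t\ge2$, the tame $t$-boundaried graphs fall into at most $t^{bt}$ classes of $\equiv$.

Let $\mathcal O_t$ be the list of all $t$-boundaried graphs within the size bound of Lemma 15. It has $2^{O(t\log t+1)}$ members and represents every free $t$-boundaried graph. Gluing a non-free graph never gives a free one. Hence two graphs have the same type if and only if they agree on all members of $\mathcal O_t$.

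We cannot afford a branching factor of $t^{O(t)}$ for a single deleted vertex. The next lemma makes the exponent proportional to the number of deletions. Its first step, passing to a spread subfamily, is standard in the study of sunflowers [ALWZ].

**Lemma 20.** *There is a constant $a$ with the following property. Let $(G,X)$ be any boundaried graph and let $t\ge\max\{2h,|X|,j\}$. Then the free graphs $(G\setminus S,X)$, where $S\subseteq V(G)\setminus X$ and $|S|=j$, have at most $t^{aj}$ distinct types.*

*Proof.* Set $a=6b+1$ and $\kappa=t^a$. Suppose that $\mathcal S$ is a family of more than $\kappa^j$ such sets with pairwise distinct types.

Choose a maximal set $C$ that is contained in more than $\kappa^{j-|C|}$ members of $\mathcal S$. Let $N$ be the number of these members and let $i=j-|C|$. Then $i\ge1$ and $N>\kappa^i$. By maximality, each vertex outside $C$ belongs to fewer than $N/\kappa$ of them. Since $\kappa\ge2ti$, there are at least $(N/2)^t$ sequences $(S_1,\dots,S_t)$ of these members that are pairwise disjoint outside $C$.

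To such a sequence, associate the graph $G\setminus C$ with boundary
$$X\cup(S_1\setminus C)\cup\dots\cup(S_t\setminus C),$$
labeled in this order. This graph is tame, and its boundary has size $|X|+ti\le2ti\le2t^2$.

Its $\equiv$-class determines the type of each $(G\setminus S_r,X)$, through the tests that delete $S_r\setminus C$ and attach edges only at $X$. The class therefore determines the whole sequence. Thus
$$(N/2)^t\le(2t^2)^{2bti},$$
which gives $N\le t^{(6b+1)i}=\kappa^i$, a contradiction. ∎

## 5 The general algorithm

We may assume that $2\le k\le n$. Set $K=2(c+1)k$, where $c\ge h$ is the constant of Lemma 13.

### 5.1 Tables

A *piece* is a pair $(U,Z)$ with $U\subseteq V(G)$, $|N(U)|\le2K$, $Z\subseteq N(U)$, and $|Z|\le k$. The set $Z$ stands for the deleted neighbors of $U$. Put
$$\mathbf G_{U,Z}=\big(G[U\cup N(U)]\setminus Z,\ N(U)\setminus Z\big).$$
A set $S\subseteq U$ is *$\mathbf O$-feasible* if $|S|\le k-|Z|$ and $(\mathbf G_{U,Z}\setminus S)\oplus\mathbf O$ is free.

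A *table* for the piece is a family of subsets of $U$ with the following property. For every $\mathbf O$ and every $\mathbf O$-feasible set $S$, it has an $\mathbf O$-feasible member $S'$ with $|S'|\le|S|$ and $w(S')\le w(S)$. It suffices to check this for $\mathbf O\in\mathcal O_{|N(U)\setminus Z|}$. Tables are weighted analogues of the exhaustive families of [JKW]. We use two operations on them.

**Reducing a table.** Discard the members that are too large or for which $\mathbf G_{U,Z}\setminus S$ is not free. Among the others, keep a lightest one for each size and type. The result is still a table, and by Lemma 20 it has at most $(2K)^{aj}$ members of size $j$. The running time is polynomial in $n$, in the size of the table, and in $2^{O(k\log k)}$.

**Merging tables.** Let $(U_1\cup U_2,Z)$ be a piece, where $U_1$ and $U_2$ are disjoint and non-adjacent. Given tables for $(U_i,Z\cap N(U_i))$, the unions of one member from each form a table for $(U_1\cup U_2,Z)$. Indeed, in a feasible set we can replace first the part in $U_1$ and then the part in $U_2$, each time regarding everything else as the graph $\mathbf O$. By reducing after every merge, we can merge up to $n$ reduced tables in time $2^{O(k\log k)}\cdot n^{O(1)}$.

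### 5.2 The algorithm

Compute the decomposition $(T,\chi)$ of Proposition 9. Its bags remain unbreakable inside their own cones.

**Observation 21.** *The bag $\chi(x)$ is $(K,K/2)$-unbreakable in $G[\mathsf{cone}(x)]$.*

*Proof.* Let $(A,B)$ be a separation of this graph of order at most $K/2$. By symmetry, assume that $A\setminus B$ contains at most $K/2$ vertices of $\mathsf{adh}(x)$. Then $(A,\,B\cup(V(G)\setminus\mathsf{int}(x)))$ is a separation of $G$ of order at most $K$, and the unbreakability of $\chi(x)$ in $G$ applies. ∎

From the leaves up, we compute a reduced table for each piece $(\mathsf{int}(x),Z)$. Fix such a piece, a graph $\mathbf O\in\mathcal O_{|\mathsf{adh}(x)\setminus Z|}$, and a budget $j\le k-|Z|$. Let $G^*=\mathbf G_{\mathsf{int}(x),Z}\oplus\mathbf O$.

Among the $\mathbf O$-feasible sets of size at most $j$, call *optimal* those of minimum weight and, subject to this, of minimum size. It suffices to find one optimal set for each $\mathbf O$ and $j$ for which one exists, since these sets form a table.

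The following procedure receives a set $P\subseteq\mathsf{int}(x)$ with $|P|\le j$, and is first called with $P=\emptyset$. A child $x'$ of $x$ is *untouched* if $P\cap\mathsf{int}(x')=\emptyset$.

**Step 1.** If $G^*\setminus P$ is free, record $P$ and return.

**Step 2.** Run `Find-Bottlenecks` on $G^*\setminus P$ with budget $k$, the set $\Lambda=\chi(x)\setminus(Z\cup P)$, and $q=K$. For each returned separation $(A,B)$, declare the following sets to be *regions*:

- each set $\mathsf{int}(x')$, for an untouched child $x'$, that meets $A\cap B$;
- the union of all sets $\mathsf{int}(x')$, for untouched children $x'$, that are contained in $A\setminus B$.

**Step 3.** Recurse on each of the following sets that has size at most $j$.

- [*Vertex branching*] The set $P\cup\{v\}$, for every $v\in\mathsf{int}(x)\setminus P$ that lies in $A\cap\chi(x)$ for a returned separation, or in $N(U)$ for a region $U$.
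- [*Region branching*] The set $P\cup S'$, for every region $U$ and every non-empty member $S'$ of a reduced table for $(U,N(U)\cap(Z\cup P))$.

At the end we keep a recorded set of minimum weight and, subject to this, of minimum size.

### 5.3 Correctness and running time

*Proof of Theorem 1.* We first check that the steps are well defined. Take a separation of $G^*\setminus P$ of order at most $ck$, restrict it to $\mathsf{cone}(x)$, and add $Z\cup P$ to both sides. This gives a separation of $G[\mathsf{cone}(x)]$ of order at most $(c+1)k=K/2$. By Observation 21, $\Lambda$ is $(K,ck)$-unbreakable, as Step 2 requires.

Each separation gives at most $ck$ regions of the first kind, and their tables are already known. The region of the second kind has its neighborhood in $(A\cap\chi(x))\cup Z\cup P$, a set of size at most $K+k$. Its table is obtained by merging.

Call $P$ *good* if some optimal set $S\supseteq P$ agrees with $P$ on $\mathsf{int}(x')$ for every touched child $x'$. If an optimal set exists, the empty set is good. A good set that is recorded in Step 1 is optimal. It remains to show that every other good set $P$ leads to a recursive call on a larger good set.

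Let $S$ witness that $P$ is good. Then $S\setminus P$ is a solution of $G^*\setminus P$. By Lemma 14, it contains a vertex $u\in A$ for some returned separation $(A,B)$. All vertices considered in vertex branching lie in $\chi(x)$. So if $S\setminus P$ contains one of them, the corresponding call is good.

Otherwise $u\notin\chi(x)$, so $u\in\mathsf{int}(x')$ for a child $x'$, which must be untouched. Since $\mathsf{int}(x')$ is connected, it either meets $A\cap B$ or lies in $A\setminus B$. Hence $u$ belongs to a region $U$, and $S\cap N(U)\subseteq P$.

Regard $G^*\setminus(U\cup S)$ as a graph with boundary $N(U)\setminus(Z\cup P)$. The set $S\cap U$ is feasible for it. The table of $U$ therefore contains a set $S'$, neither larger nor heavier than $S\cap U$, such that $(S\setminus U)\cup S'$ is $\mathbf O$-feasible. This set is again optimal, so $|S'|=|S\cap U|\ge1$. Thus $P\cup S'$ is good and is considered in region branching.

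For the running time, one call considers $k^{O(1)}\log n$ vertices and regions. By the bound on reduced tables, it makes at most $\Delta^i$ calls that add $i$ vertices, where $\Delta=k^{O(1)}\log n$. Let $N(r)$ be the largest size of a recursion tree with remaining budget $r$. Then
$$N(r)\le1+\sum_{i=1}^r\Delta^iN(r-i),$$
so $N(r)\le(3\Delta)^r$. Since $(\ln n)^k\le k!\cdot n$, there are $2^{O(k\log k)}\cdot n$ calls. Each takes time $2^{O(k\log k)}\cdot n^{O(1)}$, and each node of $T$ has $2^{O(k\log k)}$ choices of $(Z,\mathbf O,j)$.

At the root we obtain a reduced table for $(V(G),\emptyset)$. We output its lightest member, or report that there is no solution if it is empty. ∎

## 6 Algorithms for variants of the problem

The reductions below identify the original vertices by attaching cliques to them, a device taken from [GKMW]. To *attach* $K_p$ to a vertex $v$ is to add $p-1$ new vertices that form a clique with $v$.

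*Proof of Theorem 2.* Minor-closed classes are defined by finitely many excluded topological minors. So the first item is a special case of Theorem 1, and two cases of the second item remain.

In both we build a graph $G'$ with one *edge vertex* for each edge of $G$, having the weight of that edge. All other vertices receive a prohibitively large weight. Deleting edge vertices from $G'$ corresponds to deleting edges from $G$. It therefore suffices to construct, for each obstruction $F$, a graph $F'$ such that $G$ contains $F$ if and only if $G'$ contains a subdivision of $F'$.

**Topological minors.** Obtain $G'$ by subdividing every edge once and attaching $K_{h+1}$ to every original vertex. Obtain $F'$ by attaching $K_{h+1}$ to every vertex of $F$. The forward implication is immediate.

Conversely, in a subdivision of $F'$ in $G'$, each subdivided clique lies in a single block. If one of them lies in the subdivision of $G$, then $G$ contains a subdivision of $K_{h+1}$, and hence of $F$. Otherwise they are all attached cliques. They then identify distinct original vertices, which are joined by a subdivision of $F$ in $G$.

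**Immersions.** Here graphs may have parallel edges, and $n$ denotes the input size. An immersion-closed class has finitely many obstructions [RS23]. Let $e\ge2$ bound their numbers of vertices and edges, and set $p=2e(e+1)$.

The graph $G'$ has $e+1$ copies of every vertex of $G$, with $K_p$ attached to the first copy. Each edge vertex is adjacent to all copies of both endpoints of its edge. Obtain $F'$ by subdividing every edge of $F$ once and attaching $K_p$ to every original vertex.

An immersion of $F$ gives a subdivision of $F'$: the $i$-th path uses the first copies of its ends and the $(i+1)$-st copies of its internal vertices.

Conversely, consider a subdivision of $F'$ in $G'$. If all its subdivided cliques are attached cliques, its paths project to edge-disjoint walks in $G$, which yield an immersion of $F$. Otherwise, there is a subdivision of $K_p$ that uses only copies and edge vertices. Edge vertices have degree $2e+2<p-1$, so its branch vertices are copies of at least $2e$ distinct vertices of $G$. Then $G$ contains an immersion of $K_{2e}$, and hence of $F$. ∎

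## 7 Discussion and concluding remarks

**Single-exponential dependence.** A factor of $\log k$ remains between the exponent of Theorem 1 and the lower bound, and we have not been able to remove it. It arises in the decomposition of Proposition 9, in the number of types and tests, and in the number of bottlenecks. We believe that time $2^{O(k)}\cdot n^{O(1)}$ is attainable for every $\mathcal F$. A first step would be to replace the bound of Lemma 20 by $2^{O(t+j)}$.

**The polynomial factor and the constants.** We have not optimized the polynomial factor, and it is larger than the quadratic one of [MSST, GSW]. The constants depend on $\mathcal F$ through the Unique Linkage Theorem and through the function $\psi$ of (M2), for which we give no explicit bound. Theorem 1 thus provides one algorithm for each fixed $\mathcal F$.

**Other containment relations.** Section 3 uses only that a model can be found efficiently and consists of boundedly many fixed vertices and a linkage. It would be interesting to know whether Theorem 3 has an analogue for linkages with parity constraints. This could lead to comparable algorithms for hitting odd minors.

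## References

- [ALWZ] R. Alweiss, S. Lovett, K. Wu, J. Zhang. Improved bounds for the sunflower lemma. *Ann. of Math.*, 2021.
- [BG] H. Brönnimann, M. T. Goodrich. Almost optimal set covers in finite VC-dimension. *Discrete Comput. Geom.*, 1995.
- [BST] J. Baste, I. Sau, D. M. Thilikos. Hitting minors on bounded treewidth graphs. IV. An optimal algorithm. arXiv:1907.04442.
- [CKL+] M. Cygan, P. Komosa, D. Lokshtanov, M. Pilipczuk, M. Pilipczuk, S. Saurabh, M. Wahlström. Randomized contractions meet lean decompositions. *ACM Trans. Algorithms*, 2021.
- [CKLR+] J. Chen, R. D. Kleinberg, L. Lovász, R. Rajaraman, R. Sundaram, A. Vetta. (Almost) tight bounds and existence theorems for single-commodity confluent flows. *J. ACM*, 2007.
- [Cou] B. Courcelle. The monadic second-order logic of graphs. I. *Inform. and Comput.*, 1990.
- [FLMS] F. V. Fomin, D. Lokshtanov, N. Misra, S. Saurabh. Planar $\mathcal F$-Deletion: approximation, kernelization and optimal FPT algorithms. *FOCS*, 2012.
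- [FLP+] F. V. Fomin, D. Lokshtanov, F. Panolan, S. Saurabh, M. Zehavi. Hitting topological minors is FPT. *STOC*, 2020.
- [GKMW] M. Grohe, K. Kawarabayashi, D. Marx, P. Wollan. Finding topological subgraphs is fixed-parameter tractable. *STOC*, 2011.
- [GPR+] A. C. Giannopoulou, M. Pilipczuk, J.-F. Raymond, D. M. Thilikos, M. Wrochna. Linear kernels for edge deletion problems to immersion-closed graph classes. *SIAM J. Discrete Math.*, 2021.
- [GST] P. A. Golovach, G. Stamoulis, D. M. Thilikos. Hitting topological minor models in planar graphs is fixed parameter tractable. *SODA*, 2020.
- [GSW] M. Gorsky, M. T. Seweryn, S. Wiederrecht. The price of homogeneity is polynomial. arXiv:2602.01882.
- [JKW] B. M. P. Jansen, J. J. H. de Kroon, M. Włodarczyk. Vertex deletion parameterized by elimination distance and even less. *STOC*, 2021.
- [JLS] B. M. P. Jansen, D. Lokshtanov, S. Saurabh. A near-optimal planarization algorithm. *SODA*, 2014.
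- [KLP+] E. J. Kim, A. Langer, C. Paul, F. Reidl, P. Rossmanith, I. Sau, S. Sikdar. Linear kernels and single-exponential algorithms via protrusion decompositions. *ACM Trans. Algorithms*, 2016.
- [KP] T. Kociumaka, M. Pilipczuk. Deleting vertices to graphs of bounded genus. *Algorithmica*, 2019.
- [KTW] K. Kawarabayashi, R. Thomas, P. Wollan. A new proof of the flat wall theorem. *JCTB*, 2018.
- [KW] K. Kawarabayashi, P. Wollan. A shorter proof of the graph minor algorithm: the unique linkage theorem. *STOC*, 2010.
- [Mad] W. Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. *Math. Ann.*, 1967.
- [MSST] L. Morelle, I. Sau, G. Stamoulis, D. M. Thilikos. Faster parameterized algorithms for modification problems to minor-closed classes. *ICALP*, 2023.
- [RS13], [RS20], [RS21], [RS22], [RS23] N. Robertson, P. D. Seymour. Graph Minors XIII, XX, XXI, XXII, and XXIII. *JCTB*, 1995, 2004, 2009, 2012, and 2010.
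- [SSS+] N. Schirrmacher, S. Siebertz, G. Stamoulis, D. M. Thilikos, A. Vigny. Model checking disjoint-paths logic on topological-minor-free graph classes. *LICS*, 2024.
- [SST] I. Sau, G. Stamoulis, D. M. Thilikos. $k$-apices of minor-closed graph classes. II. Parameterized algorithms. arXiv:2004.12692.
- [Win] S. Win. On a connection between the existence of $k$-trees and the toughness of a graph. *Graphs Combin.*, 1989.
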